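\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Sums and differences of zeroes of the zeta-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The linear independence conjecture predicts that the zeroes of the Riemann zeta-function with ordinates in $[T,2T]$ have about $T^{2}\log^{2}T$ distinct differences, while counting the zeroes gives only $T\log T$. We prove unconditionally that there are $\gg T^{3/2}/\log^{2}T$ distinct differences, and at least $T^{2-2^{1-k}-o(1)}$ distinct sums of $k$ zeroes. We also show that the zeroes lie in no generalised arithmetic progression of bounded rank and size $T^{2-\epsilon}$, and that they occupy $\gg T^{1/2}/\log^{2}T$ classes to any fixed imaginary modulus.
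\end{abstract}

\section{Introduction and Results}

Write $\rho=\beta+i\gamma$ for a non-trivial zero of $\zeta(s)$. The positive ordinates $\gamma_{1},\gamma_{2},\ldots$ are conjectured to be linearly independent over the rationals, so that a relation
\begin{equation}\label{rel}
c_{1}\gamma_{1}+\cdots+c_{N}\gamma_{N}=0
\end{equation}
with integer coefficients should force every $c_{n}$ to vanish. Ingham \cite{Ingham} proved that, on this conjecture, the summatory function $M(x)$ of the M\"obius function is not $O(x^{1/2})$. Bateman et al.\ \cite{Bateman} and Grosswald \cite{Grosswald} showed that much can be deduced by excluding (\ref{rel}) for small coefficients only. Best and Trudgian \cite{BT} did this by computer for 500 zeroes, and obtained $\limsup |M(x)|x^{-1/2}\geq 1.6383$. Hurst \cite{Hurst} has since reached $1.8376$.

A computation sees finitely many zeroes, and about the whole set very little has been proved. Not one ordinate is known to be irrational \cite[\S 1]{MN}. The theoretical evidence for the conjecture mostly concerns a fixed arithmetic progression on the critical line. Following Putnam \cite{Putnam} and Martin and Ng \cite{MN}, Li and Radziwi\l\l\ \cite{LR} showed that at least one third of its points are not zeroes. On the Riemann hypothesis one half is known \cite{FSZ}.

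These results allow the zeroes near height $T$ to satisfy nearly as many relations as a set of their size can. For example, they allow all of those zeroes to lie in one progression of difference $1/(100\log T)$. The known correlations of zeroes are also compatible with a lattice, as Lagarias and Rodgers \cite{LaR} have shown. Our object is to exclude such behaviour, with a power of $T$ to spare.

Let $\Z$ be the set of distinct zeroes with $T\leq\gamma\leq 2T$, where $T$ is large.

\begin{theorem}\label{main}
Fix $k\geq 2$ and signs $\epsilon_{1},\ldots,\epsilon_{k}$. As $\rho_{1},\ldots,\rho_{k}$ range over $\Z$, the number of distinct values of $\epsilon_{1}\rho_{1}+\cdots+\epsilon_{k}\rho_{k}$ is
\begin{equation*}
\gg_{k} T^{2-2^{1-k}}(\log T)^{2-2k}.
\end{equation*}
In particular, there are $\gg T^{3/2}/\log^{2}T$ distinct differences $\rho-\rho'$.
\end{theorem}

The conjectured order is $(T\log T)^{k}$. We know of no earlier lower bound better than $T\log T$, which is the number of zeroes. Theorem \ref{main} is unconditional. On the Riemann hypothesis it becomes a statement about the ordinates, as do the results below.

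\begin{cor}\label{gap}
Fix $r\geq 1$ and $\epsilon>0$. Suppose that every zero in $\Z$ has the form $\omega_{0}+a_{1}\omega_{1}+\cdots+a_{r}\omega_{r}$ with integers $|a_{j}|\leq N_{j}$. Here $N_{j}\geq 1$, and the $\omega_{j}$ are any complex numbers, which may depend on $T$. Then $N_{1}\cdots N_{r}\gg_{r,\epsilon}T^{2-\epsilon}$.
\end{cor}

The same method limits how well the zeroes can be covered by parallel progressions, or approximated by a single one.

\begin{theorem}\label{classes}
Uniformly for $0<\alpha\leq T/4$, the zeroes in $\Z$ occupy $\gg\sqrt{\alpha T}/\log^{2}T$ distinct classes modulo $i\alpha\mathbb{Z}$.
\end{theorem}

\begin{theorem}\label{approx}
There is an absolute constant $C_{0}$ with the following property. Let $s_{0}\in\mathbb{C}$, let $q\geq 1$ be real, and suppose that $H=C_{0}q\log^{4}T\leq T$. Then some zero with $T\leq\gamma\leq T+H$ is at distance more than $e^{-H}$ from the progression $\{s_{0}+im/q: m\in\mathbb{Z}\}$.
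\end{theorem}

\begin{cor}\label{denom}
Fix $\omega>0$. Suppose that every zero in $\Z$ has the form $\frac12+i\omega a/b$ with positive integers $a$ and $b$. Then the largest denominator $b$ is $\gg_{\omega}T^{1/4}/\log T$, and the least common multiple of the denominators is $\gg_{\omega}T/\log^{4}T$.
\end{cor}

These results fall short of the conjecture itself, and they do not improve the bounds for $M(x)$. We describe the limits of the method in \S\ref{limits}.

\section{Outline}

Suppose that the zeroes had few differences. By the pigeonhole principle, some non-trivial product $\prod\zeta(s+it_{j})^{c_{j}}$, in which the $t_{j}$ are ordinates, would have neither zeroes nor poles in a large disc. The Euler product would then make its logarithmic derivative exponentially small on the disc. The functional equation would force the gamma factors to cancel to the same accuracy, and we shall see that they cannot.

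There are three precedents. Iosevich and Kolountzakis \cite{IK} proved, in the tradition of Szeg\H{o}'s theorem on power series, that a set of finite local complexity with a spectral gap is periodic; see \cite[Thm 5.1]{KL} for this formulation. The zeroes have a spectral gap of a kind, because there is no prime below $2$. That theorem is proved by compactness, and gives no bounds. Secondly, Borwein, Erd\'elyi and K\'os \cite{BEK} showed that a polynomial of degree $n$ with coefficients $0,\pm1$ vanishes to order $O(\sqrt{n})$ at $1$. Lemma \ref{join} below is modelled on this square-root phenomenon. Finally, Elekes, Nathanson and Ruzsa \cite{ENR} obtained the exponents $2-2^{1-k}$ for sums of a convex sequence. The zeroes do not form a convex sequence, and our proof is different.

Fix an integer $A\geq 6$, let $T$ be large in terms of $A$, and put $Y=\lceil T^{A}\rceil$. Constants may depend on $A$. Let $\Delta(z,r)$ be the closed disc with centre $z$ and radius $r$. By a \textit{divisor} we mean a function $\nu:\mathbb{C}\to\mathbb{Z}$ of finite support. Its \textit{mass} is $\sum_{w}|\nu(w)|$, and we write
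\begin{equation*}
\widehat{\nu}(s)=\sum_{w}\frac{\nu(w)}{s-w}.
\end{equation*}
The argument is iterated by means of the following quantitative form of independence.

\begin{defn}\label{indep}
Let $T^{-2}\leq r\leq T/2$ and $K\geq\log T$. Let $\nu_{1},\ldots,\nu_{n}$ be non-negative divisors supported in $\Delta(z,r)$, with total mass at most $Y$. They are $K$-independent in $\Delta(z,r)$ if
\begin{equation*}
\sup_{|s-z|\geq 2r}|\widehat{\nu}(s)|\geq e^{-K}
\end{equation*}
whenever $\nu=\sum c_{j}\nu_{j}$ with integers $|c_{j}|\leq Y$, not all zero.
\end{defn}

Every such combination $\nu$ has mass at most $Y^{2}$. Independence is preserved if we increase $K$, or if we translate or negate the disc and the divisors together. A unit mass at $z$ is $(\log T)$-independent in $\Delta(z,r)$. The \textit{support} of a family is the union of the supports of its members.

\begin{Lem}\label{count}
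Let $\nu_{1},\ldots,\nu_{n}$ be $K$-independent in $\Delta(z,r)$, where $r\geq 1$. Then their support cannot be covered by fewer than $n/2$ discs of radius $e^{-K}Y^{-3}$. In particular, it has at least $n/2$ points.
\end{Lem}

\begin{proof}
Otherwise, split the support into $m<n/2$ parts of diameter at most $2e^{-K}Y^{-3}$. Each of the $Y^{n}$ combinations $\sum a_{j}\nu_{j}$ with $0\leq a_{j}<Y$ gives each part a total weight in $[0,Y^{2})$. Since $Y^{2m}<Y^{n}$, two combinations give the same weight to every part. Their difference $\nu$ gives every part weight zero. If $w$ and $w'$ lie in the same part and $|s-z|\geq 2r$, then
\begin{equation*}
\left|\frac{1}{s-w}-\frac{1}{s-w'}\right|\leq 2e^{-K}Y^{-3}.
\end{equation*}
Hence $|\widehat{\nu}(s)|\leq 2e^{-K}/Y$, contrary to Definition \ref{indep}.
\end{proof}

It is therefore enough to find large independent families supported on sums of zeroes. The next theorem shows that adding a zero enlarges such a family.

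\begin{theorem}\label{step}
There is a constant $C$ with the following property. Let $\nu_{1},\ldots,\nu_{n}$ be $K$-independent in $\Delta(0,T/8)$, with total mass $W\leq Y/T^{2}$ and with support $S$ in the strip $|\re w|\leq A$. Suppose that $L=CK\log T\leq T/16$. Then there is a family of at least $nT/(80L)$ divisors, supported in $S+\Z-3iT/2$ and of total mass at most $T^{2}W$, which is $C\sqrt{TL}$-independent in $\Delta(0,T/8)$.
\end{theorem}

\section{Construction}

The new family in Theorem \ref{step} is built in three steps.
\begin{enumerate}
\item Convolve each $\nu_{j}$ with the zeroes of $\zeta(s)$.
\item Restrict the results to a disc of radius $L$. Lemma \ref{add} shows that the $n$ restrictions are still independent.
\item Do this for about $T/L$ separated discs. Lemma \ref{join} shows that all the restrictions are independent together.
\end{enumerate}

\subsection{Finer details}

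We make repeated use of the two-constants theorem in the following form. It results from applying Hadamard's three-circles theorem along a chain of discs.

\begin{quote}
(P) Let $\Omega$ be a domain containing a closed disc $E$ and a compact set $E'$. There is a $\theta>0$, depending only on $(\Omega,E,E')$ up to similarity, with the following property. If $h$ is holomorphic with $|h|\leq U$ in $\Omega$, and $|h|\leq Ue^{-x}$ on $E$ for some $x\geq 0$, then $|h|\leq Ue^{-\theta x}$ on $E'$.
\end{quote}
In every application the triple $(\Omega,E,E')$ is fixed up to similarity, so $\theta$ is absolute.

\begin{Lem}\label{join}
There is a constant $C_{1}\geq 1$ with the following property. Let $T^{-2}\leq r\leq R\leq T/2$. Let $z_{1},\ldots,z_{m}$ be points of the imaginary axis, at least $5r$ apart, with $\Delta(z_{j},r)\subset\Delta(z,R)$. For each $j$ take a family that is $K$-independent in $\Delta(z_{j},r)$, and suppose that these families together have mass at most $Y$. Then their union is $C_{1}K\sqrt{R/r}$-independent in $\Delta(z,R)$.
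\end{Lem}

\begin{proof}
Put $K'=C_{1}K\sqrt{R/r}$. Suppose that a combination $\nu$, with coefficients as in Definition \ref{indep}, has $|\widehat{\nu}(s)|<e^{-K'}$ for $|s-z|\geq 2R$. Among the families that receive a non-zero coefficient, let the $j$th be the highest, and let $\nu'$ be its contribution to $\nu$.

Put $v=(s-z_{j})/(ir)$ and $h(v)=\widehat{\nu}(s)$. In the $v$-plane, $\nu'$ is supported in $|v|\leq 1$, and $\nu-\nu'$ is supported in the half-strip $\re v\leq-4$, $|\im v|\leq 1$. Let $\Omega$ be the set of points at distance more than $\frac12$ from both of these regions. Then $\Omega$ is a domain, and in it $h$ is holomorphic with $|h|\leq 2Y^{2}/r\leq Y^{3}$.

Let $V=100R/r$, so that $|h|\leq e^{-K'}$ on $|v|=V$. Consider the region
\begin{equation*}
\re\sqrt{v}\geq 2,\qquad |v|\leq V.
\end{equation*}
The first condition is equivalent to $|v|+\re v\geq 8$, whereas $|v|+\re v\leq 3$ outside $\Omega$. So the region lies in $\Omega$. The function
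\begin{equation*}
h(v)\exp\left(K'(\sqrt{v}-2)/\sqrt{V}\right)
\end{equation*}
has modulus at most $Y^{3}$ on both parts of its boundary, and hence throughout. On $\Delta(10,1)$ we have $\re\sqrt{v}\geq 3$, so there
\begin{equation*}
|h|\leq Y^{3}\exp(-K'/\sqrt{V})=Y^{3}\exp(-C_{1}K/10).
\end{equation*}
By (P), $|h|\leq Y^{3}\exp(-\theta C_{1}K/10)$ on the circle $|v|=7/4$.

This circle separates the support of $\nu'$ from that of $\nu-\nu'$. Thus, for $|v|\geq 2$, the residue theorem gives
\begin{equation*}
|\widehat{\nu'}(s)|=\left|\frac{1}{2\pi i}\int_{|u|=7/4}\frac{h(u)}{v-u}\,du\right|\leq 7Y^{3}\exp(-\theta C_{1}K/10).
\end{equation*}
Since $K\geq\log T$, the right side is less than $e^{-K}$ when $C_{1}$ is large. This contradicts the independence of the $j$th family.
\end{proof}

\subsection{Adding a zero}

Sums over zeroes count multiplicity. We need the following standard facts, in which $s=\sigma+i\tau$. For $\tau\geq 2$, there are $O(\log\tau)$ zeroes with $|\gamma-\tau|\leq 1$, and
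\begin{equation}\label{partial}
\frac{\zeta'}{\zeta}(s)=\sum_{|\gamma-\tau|\leq 1}\frac{1}{s-\rho}+O(\log\tau)\qquad(-1\leq\sigma\leq 2);
\end{equation}
see \cite[Thms 9.2 and 9.6(A)]{Titch}. The Euler product gives
\begin{equation}\label{euler}
\frac{\zeta'}{\zeta}(s)\ll 2^{-\sigma}\qquad(\sigma\geq 2),
\end{equation}
and the functional equation gives
\begin{equation}\label{fe}
\frac{\zeta'}{\zeta}(s)+\frac{\zeta'}{\zeta}(1-s)=X(s):=\log 2\pi+\frac{\pi}{2}\tan\frac{\pi s}{2}-\frac{\Gamma'}{\Gamma}(s).
\end{equation}
Since $\Gamma(s+1)=s\Gamma(s)$, we have
\begin{equation}\label{diff}
X(s)-X(s+1)=\frac{1}{s}+\frac{\pi}{\sin\pi s}.
\end{equation}

\begin{Lem}\label{add}
There is a constant $C_{2}\geq 1$ with the following property. Let $\nu_{1},\ldots,\nu_{n}$ be $K$-independent in $\Delta(0,R)$, where $1\leq R\leq T/8$. Suppose that they have total mass at most $Y/T^{2}$ and are supported in $|\re w|\leq A$. Let $T\leq t\leq 2T$ and $C_{2}K\log T\leq L\leq T/8$. Define
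\begin{equation*}
\lambda_{j}(x)=\sum_{\rho}\nu_{j}(x-\rho)\quad\textrm{for } x\in\Delta(it,L),
\end{equation*}
and put $\lambda_{j}(x)=0$ elsewhere. Then $\lambda_{1},\ldots,\lambda_{n}$ are $L$-independent in $\Delta(it,L)$.
\end{Lem}

\begin{proof}
Fewer than $T^{2}$ zeroes contribute, so the $\lambda_{j}$ have total mass at most $Y$. Note that $L\geq\log^{2}T$. Take integers $|c_{j}|\leq Y$, not all zero, and put $\nu=\sum c_{j}\nu_{j}$ and $\lambda=\sum c_{j}\lambda_{j}$. Suppose, for a contradiction, that
\begin{equation}\label{small}
|\widehat{\lambda}(s)|<e^{-L}\qquad(|s-it|\geq 2L).
\end{equation}
Below, $c$ denotes a positive absolute constant that may change from line to line. Define
\begin{equation*}
f(s)=\sum_{w}\nu(w)\frac{\zeta'}{\zeta}(s-w)-\widehat{\lambda}(s),\qquad
g(s)=\sum_{w}\nu(w)\frac{\zeta'}{\zeta}(1-s+w)+\widehat{\lambda}(s).
\end{equation*}
By (\ref{fe}),
\begin{equation}\label{fg}
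f(s)+g(s)=\sum_{w}\nu(w)X(s-w).
\end{equation}

\textit{Step 1: $f$ and $g$ are holomorphic and bounded by $Y^{3}$ on $\Delta(it,L/2)$.} Let $s$ lie in this disc and $w$ in the support of $\nu$, and write $s-w=\sigma+i\tau$. Then $|\sigma|\leq T/8$ and $T/2\leq\tau\leq 3T$. Hence $X(s-w)$ is holomorphic, and is $O(\log T)$ by Stirling's formula. We have
\begin{equation*}
f(s)=\sum_{w}\nu(w)\left\{\frac{\zeta'}{\zeta}(s-w)-\sum_{|w+\rho-it|\leq L}\frac{1}{s-w-\rho}\right\}.
\end{equation*}
The inner sum has $O(T\log T)$ terms. It includes every zero with $|\gamma-\tau|\leq 1$, since such a zero has $|w+\rho-it|\leq L/2+A+2\leq L$. The expression in braces is therefore holomorphic. It is $O(T\log T)$, by (\ref{partial}) if $-1\leq\sigma\leq 2$, by (\ref{euler}) if $\sigma\geq 2$, and by (\ref{euler}) and (\ref{fe}) if $\sigma\leq-1$. This proves the claim for $f$, and the claim for $g$ follows from (\ref{fg}).

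\textit{Step 2: $f$ and $g$ are exponentially small on $\Delta(it,L/4)$.} The support of $\lambda$ lies in $\Delta(it,L)$ and in the strip $|\re x|\leq A+1$. So $\widehat{\lambda}$ is holomorphic and bounded by $Y^{2}$ outside the rectangle
\begin{equation*}
|\re s|\leq L/16,\qquad |\im s-t|\leq 3L/2.
\end{equation*}
Apply (P) in the exterior of this rectangle, using (\ref{small}) on $\Delta(it+3L,L)$. We find that $|\widehat{\lambda}|\leq Y^{2}e^{-cL}$ on the two discs $E_{\pm}=\Delta(it\pm L/4,L/8)$.

On $E_{+}$ we have $\re(s-w)\geq L/8-A$, so (\ref{euler}) gives $|f|\leq Y^{3}e^{-cL}$ there. On $E_{-}$ we have $\re(1-s+w)\geq L/8-A$, so $|g|\leq Y^{3}e^{-cL}$ there. Now apply (P) to $f$ and to $g$ in the interior of $\Delta(it,L/2)$. By Step 1,
\begin{equation*}
|f(s)|+|g(s)|\leq 2Y^{3}e^{-cL}\qquad(s\in\Delta(it,L/4)).
\end{equation*}

\textit{Step 3: $\widehat{\nu}$ is exponentially small near $it$.} Let $s\in\Delta(it,1)$. Subtract (\ref{fg}) at $s+1$ from (\ref{fg}) at $s$, and use (\ref{diff}). This gives
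\begin{equation*}
\left|\widehat{\nu}(s)+\sum_{w}\frac{\pi\nu(w)}{\sin\pi(s-w)}\right|\leq 4Y^{3}e^{-cL}.
\end{equation*}
Since $\im(s-w)\geq T/2$, each sine exceeds $e^{T}$ in modulus. Hence
\begin{equation}\label{near}
|\widehat{\nu}(s)|\leq Y^{4}e^{-cL}\qquad(s\in\Delta(it,1)).
\end{equation}

\textit{Step 4: $\widehat{\nu}$ is small for $|s|\geq 2R$.} The function $h(u)=\widehat{\nu}(3R/(2u))$, with $h(0)=0$, is holomorphic and bounded by $Y^{4}$ for $|u|<1$. The point $u_{0}=3R/(2it)$ satisfies $3/(4T)\leq|u_{0}|\leq 3/16$. If $|u-u_{0}|\leq T^{-3}$, then
\begin{equation*}
\left|\frac{3R}{2u}-it\right|=\frac{t\,|u-u_{0}|}{|u|}<1,
\end{equation*}
so (\ref{near}) applies to $h(u)$. Use the three-circles theorem with centre $u_{0}$ and radii $T^{-3}$, $\frac14$ and $\frac12$. It shows that $|h|\leq Y^{4}\exp(-cL/\log T)$ on $\Delta(u_{0},\frac14)$, which contains $\Delta(0,\frac1{16})$. By (P), a bound of the same form holds on $\Delta(0,\frac34)$. That is,
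\begin{equation*}
\sup_{|s|\geq 2R}|\widehat{\nu}(s)|\leq Y^{4}\exp(-cL/\log T)\leq Y^{4}\exp(-cC_{2}K).
\end{equation*}
Since $K\geq\log T$, this is less than $e^{-K}$ when $C_{2}$ is large. This contradicts the independence of the $\nu_{j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step}]
Take $C=\max(C_{1},C_{2})$. Apply Lemma \ref{add} with $R=T/8$ and with $t=3T/2+5Lm$, for each integer $m$ with $|5Lm|\leq T/16$. There are at least $T/(80L)$ such $m$. Every contributing zero has $|\gamma-3T/2|\leq T/4$, and so belongs to $\Z$.

The discs $\Delta(it,L)$ are disjoint, so all the resulting divisors together have mass at most $T^{2}W\leq Y$. The discs lie in $\Delta(3iT/2,T/8)$ and their centres are $5L$ apart. By Lemma \ref{join} the divisors are $C\sqrt{TL}$-independent in that disc. Now translate by $-3iT/2$.
\end{proof}

\subsection{Results}

\begin{proof}[Proof of Theorem \ref{main}]
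Take $A=3k$. We show, for $1\leq j\leq k$, that there is a family of $n_{j}$ divisors which is $K_{j}$-independent in $\Delta(0,T/8)$, where
\begin{equation*}
n_{j}\gg T^{2-2^{1-j}}(\log T)^{2-2j},\qquad K_{j}\asymp T^{1-2^{-j}}\log T.
\end{equation*}
The family will have total mass at most $T^{2j-1}$. Its support will lie in the strip $|\re w|\leq j$, and in a translate of $\epsilon_{1}\Z+\cdots+\epsilon_{j}\Z$.

Selberg \cite{Selberg} proved that there are $\gg U\log T$ zeroes on the critical line with ordinates in $[T,T+U]$, whenever $T^{a}\leq U\leq T$ with fixed $a>\frac12$. Take $U=T/8$. A unit interval contains $O(\log T)$ ordinates, so we may choose $n_{1}\gg T$ of these zeroes with ordinates at least $5$ apart. Place unit masses at the points $\epsilon_{1}i(\gamma-17T/16)$. Lemma \ref{join}, with $r=1$, $R=T/8$ and $K=\log T$, gives the case $j=1$.

Suppose that the claim holds for some $j<k$. Multiply the points of the support by $\epsilon_{j+1}$, apply Theorem \ref{step}, and multiply by $\epsilon_{j+1}$ again. Here $L\asymp T^{1-2^{-j}}\log^{2}T$, which is at most $T/16$ for large $T$. We obtain
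\begin{equation*}
n_{j+1}\gg n_{j}\,\frac{T^{2^{-j}}}{\log^{2}T},\qquad K_{j+1}=C\sqrt{TL}\asymp T^{1-2^{-j-1}}\log T.
\end{equation*}
The conditions on mass and support follow from Theorem \ref{step}, since $0<\beta<1$. This completes the induction. By Lemma \ref{count}, the set $\epsilon_{1}\Z+\cdots+\epsilon_{k}\Z$ has at least $n_{k}/2$ points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gap}]
The sums of $k$ elements of $\Z$ take at most
\begin{equation*}
\prod_{j\leq r}(2kN_{j}+1)\leq(3k)^{r}N_{1}\cdots N_{r}
\end{equation*}
values. Choose $k\geq 2$ with $2^{1-k}<\epsilon$, and apply Theorem \ref{main}.
\end{proof}

\subsection{Other theorems}

For the remaining results we take $A=6$, and start from a progression in place of the zeroes.

\begin{proof}[Proof of Theorem \ref{classes}]
The result is trivial if $\alpha<1/T$, so suppose otherwise. Place unit masses at the points of
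\begin{equation*}
S=\{i\alpha m: m\in\mathbb{Z},\ |\alpha m|\leq T/16\}.
\end{equation*}
Their number $n$ lies between $T/(16\alpha)$ and $T^{2}$. By Lemma \ref{join} with $r=\alpha/5$, they are $K$-independent in $\Delta(0,T/8)$, where $K\asymp\sqrt{T/\alpha}\,\log T$. Put $L=CK\log T$. We must show that $\Z$ occupies $\gg T/L$ classes, which is trivial if $L>T/16$.

If $L\leq T/16$, then Theorem \ref{step} and Lemma \ref{count} give
\begin{equation*}
|S+\Z|\geq\frac{nT}{160L}\gg\frac{T}{\alpha}\cdot\frac{T}{L}.
\end{equation*}
The set $S+\Z$ occupies the same classes as $\Z$, and it has at most $2T/\alpha$ points in each.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Take $C_{0}=(1000C_{1}C_{2})^{2}$. Place unit masses at the points $im/q$ with $|m/q|\leq H/16$. Their number $n$ lies between $qH/16$ and $T^{2}$. By Lemma \ref{join} with $r=1/(5q)$, they are $K$-independent in $\Delta(0,H/8)$, where $K=C_{1}\sqrt{qH}\log T$.

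We have $C_{2}K\log T=H/1000$, so Lemma \ref{add} applies with $L=H/1000$ and $t=T+H/2$. Every contributing zero has $T\leq\gamma\leq T+H$. Suppose that all such zeroes were within $e^{-H}$ of the progression $\{s_{0}+im/q\}$. The same would then be true of the support of the $\lambda_{j}$, which lies in $\Delta(it,L)$. That support would be covered by at most
\begin{equation*}
2q(L+1)+1\leq 3qL<n/2
\end{equation*}
discs of radius $e^{-H}$. Since $e^{-H}\leq e^{-L}Y^{-3}$, this contradicts Lemma \ref{count}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{denom}]
If every denominator is at most $Q$, then $\Z$ occupies at most $Q^{2}$ classes modulo $i\omega\mathbb{Z}$. If every denominator divides $q$, then $\Z$ occupies one class modulo $i(\omega/q)\mathbb{Z}$. Apply Theorem \ref{classes} with $\alpha=\omega$ and with $\alpha=\omega/q$.
\end{proof}

\subsection{Improvements}\label{limits}

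Each application of Theorem \ref{step} replaces $K$ by about $\sqrt{TK}$, and the families that arise have about $K^{2}$ members. The theorem ceases to apply as $K$ approaches $T$. This is why our exponents tend to $2$ rather than growing with $k$.

In particular, the argument does not exclude the possibility that, for every large $T$, the ordinates in $[T,2T]$ are rational with a common denominator of size $T^{2}$. A proof that some ordinate is irrational would need a further idea. We expect the same to be true of a proof that $M(x)x^{-1/2}$ is unbounded. A nearer goal is to raise the exponent $3/2$ for differences towards the conjectured value $2$.

\end{document}
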